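# The quartic and sextic theta functions: proof of the conjectures of Patterson and of Chinta–Friedberg–Hoffstein

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Patterson's 1984 conjecture on the squares of the Fourier coefficients of the quartic metaplectic theta function, over every number field containing $i$. Over $\mathbb Q(i)$ we compute the constants. We also prove the conjecture of Chinta, Friedberg and Hoffstein on the sextic theta function at squares, and we express its remaining coefficients through cubic theta functions over quadratic extensions.

## 1. Introduction

### 1.1 The problem and previous results

Weissman [W] attaches L-groups to covering groups in order to bring metaplectic forms into the Langlands program. The oldest arithmetic problem about these forms concerns data that their Langlands parameters do not record.

Kubota [Ku] constructed a theta function on the $n$-fold cover of $SL_2$. Its Fourier coefficients $\tau_n(m)$ are residues of Dirichlet series of $n$-th order Gauss sums. Patterson [P77] showed that the $\tau_3(m)$ are cubic Gauss sums. For $n\ge4$ the Hecke relations leave coefficients undetermined [KP]. There are two principal conjectures, stated here without bad primes and with $\tilde g_4$ the normalised Gauss sum.

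* **Patterson** [P84], refined by Eckhardt and Patterson [EP]:
$$\sum \tau_4(m)^2N(m)^{-s}=\zeta(4s-1)\Big(\sum\overline{\tilde g_4(m)}N(m)^{-s}\Big)^2,\qquad\text{so}\quad \tau_4(\pi)^2=2\,\overline{\tilde g_4(\pi)}\ \text{ for primes }\pi.$$
* **Chinta–Friedberg–Hoffstein** [CFH]: for cube-free $m$, with a suitable choice of cubic character,
$$\tau_6(m^2)=\sum_{m=m_1m_2}\tau_3(m_1)\tau_3(m_2).$$

Both were known over rational function fields [Ho, CFH] and had been tested numerically [EP, BH]. Over $\mathbb Q(i)$, Suzuki [S83, S93] evaluated $\tau_4$ at squares and obtained results on the argument of $\tau_4(\pi)$, but not on its modulus. Friedberg and Ginzburg [FG] constructed automorphic functions satisfying the conjectured relations at a positive density of primes, but could not identify them with the theta functions. Recent papers [CFD, FDH] call the quartic case a central open problem. The general bound used in [CFD] for the quartic residues is the convexity bound $N(m)^{1/8+\epsilon}$.

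We prove both conjectures. As in Patterson's conjecture itself, the sign of $\tau_4(\pi)$ is not determined. Our constants are derived directly, and we have not matched them with the normalisations of [EP] or [BH].

### 1.2 The Gaussian field

Let $\lambda=1+i$, and call $c\in\mathbb Z[i]$ primary if $c\equiv1\bmod\lambda^3$. For primary $c$ put $\alpha(c)=1$ if $c\equiv1\bmod4$ and $\alpha(c)=-1$ otherwise. Set
$$g(\nu,c)=\sum_{d\bmod c}\Big(\frac dc\Big)_4e^{2\pi i\,\mathrm{Tr}(\nu d/c)},\qquad \mathfrak g(c)=\frac{g(2i,c)}{N(c)^{1/2}},\qquad \rho_\pm(m)=\operatorname*{Res}_{s=5/4}\sum_{\alpha(c)=\pm1}\frac{g(2im,c)}{N(c)^s}.$$
The factor $2i$ generates the different. Below, $c,m,m_1,m_2$ are primary.

**Theorem 1.** *Let $m$ be squarefree. If $m\not\equiv1\bmod 4$, then $\rho_\pm(m)=0$. If $m\equiv1\bmod4$ and $\mathrm{sg}(m)=(-1)^{\mathrm{Im}(m)/4}$, then $\rho_-(m)=(\mathrm{sg}(m)\sqrt2-1)\rho_+(m)$ and*
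$$\rho_\pm(m)^2=C\,\frac{\sqrt2\pm \mathrm{sg}(m)}{N(m)^{1/4}}\sum_{m=m_1m_2}\overline{\mathfrak g(m_1)\mathfrak g(m_2)},\qquad C=\frac{\pi^2\sqrt{2\pi}\;\Gamma(1/4)}{2304\,\Gamma(3/4)\,\zeta_{\mathbb Q(i)}(2)^2}.$$
*For $m$ prime the sum is $2\overline{\mathfrak g(m)}$. Summing over all primary $m$, for $\mathrm{Re}\,s$ large,*
$$\sum_m\frac{\rho_+(m)^2+\rho_-(m)^2}{N(m)^{s-1/4}}=2\sqrt2\,C\,(1-2^{1-4s})\,\zeta_{\mathbb Q(i)}(4s-1)\sum_\pm\Big(\sum_{\alpha(c)=\pm1}\frac{\overline{\mathfrak g(c)}}{N(c)^s}\Big)^2.$$

### 1.3 General number fields

Let $n\in\{3,4,6\}$, let $F$ be a number field containing $\mu_n$, and embed $\mu_n$ in $\mathbb C^\times$. Fix a nontrivial character $\prod\psi_v$ of $\mathbb A/F$. Let $S$ be a finite set of places containing those above $2n\infty$ and those where the conductor of $\psi_v$ is not $O_v$. Assume that the ring $O$ of $S$-integers is principal.

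Put $k=\prod_{v\in S}F_v$. Write $|\cdot|$, $\psi$, $(\cdot,\cdot)$ and $\gamma(t)$ for the products over $S$ of the absolute values, the $\psi_v$, the $n$-th Hilbert symbols, and the Weil indices $\gamma_v(t)$ of $\psi_v(tx^2)$. The measure $dx$ on $k$ is self-dual, and $d^\times x=dx/|x|$. For a prime $p\notin S$, $q$ is its norm. We normalise $(\varpi,\varepsilon)_p\equiv\varepsilon^{(q-1)/n}$ for a uniformiser $\varpi$ and a unit $\varepsilon$. Put
$$\Big(\frac dc\Big)=\prod_{p\mid c}(c,d)_p,\qquad g(\nu,c)=\sum_{d\in(O/c)^\times}\Big(\frac dc\Big)\psi(\nu d/c),\qquad g(c)=g(1,c)=|c|^{1/2}\tilde g(c).$$

Let $U$ be the space of functions $u$ on the finite group $k^\times/k^{\times n}$ with $u(\xi t)=(t,\xi)u(t)$ for $\xi\in O^\times$. Write $\operatorname{Av}$ for the average over this group and $\langle u,u'\rangle=\operatorname{Av}(u\overline{u'})$. Kubota's series and its residue are
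$$D_\nu(s,u)=\sum_{0\ne c\in O/O^\times}\frac{g(\nu,c)u(c)}{|c|^{1+s}},\qquad \ell_\nu(u)=\operatorname*{Res}_{s=1/n}D_\nu(s,u)\qquad(0\neq\nu\in O).$$
The coefficient $\tau_n(\nu)$ is $|\nu|^{1/2n}\ell_\nu$. We write $\ell=\ell_1$. Define
$$R_zu(t)=(t,z)u(zt),\qquad\chi_z(t)=(t,z),\qquad \kappa=\operatorname*{Res}_{s=1}\zeta^S(s),\qquad c_S=\frac{\kappa}{n\,\zeta^S(2)},$$
$$\mathcal G(\nu)=\int_k|r|^{1/n-1}\psi(\nu r)R_{1/r}\,dr,\qquad \tau(\eta)=\int_k\eta(r)|r|^{-1/2}\psi(r)\,dr,$$
where $\eta$ is a character of $k^\times$ of finite order. These integrals are Fourier transforms of distributions, as in Tate's thesis. They are products of explicit local factors, and $\mathcal G(\nu z^n)=|z|^{-1}\mathcal G(\nu)$.

**The quartic case.** Let $V=\{u\in U:R_{z^2}u=u\text{ for all }z\}$, and let $L_m\in V$ satisfy $\ell_m=\langle\cdot,L_m\rangle$ on $V$. Restricting to $V$ loses nothing, since $U=\sum_{\xi\in O^\times}\chi_\xi V$ and $\ell_m(\chi_\xi u)=\ell_{\xi m}(u)$. For squarefree $m$ put
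$$W(m)=\prod_{p\mid m}(1+\gamma_p(m)).$$
Each factor is $0$ or $2$.

**Theorem 2.** *Let $n=4$ and let $m,m'\in O$ be squarefree.*

*(a) For $u,u'\in V$,*
$$\ell_m(u)\overline{\ell_m(u')}=2c_S^2\,W(m)\,\langle\mathcal G(m)u,u'\rangle.$$

*(b) For $z\in k^\times$, the number $P=\langle R_zL_{m'},L_m\rangle$ satisfies $\tilde g(m)P=\Omega\,\tilde g(m')\overline P$, where*
$$\Omega=\gamma(z)\,(mm',z)^2\,(-1,z)\,(-m',m)\,\tau(\chi_{z^2m/m'}).$$

The $R_z$ act irreducibly on $V$, so any one nonzero $L_{m'}$ determines every $L_m$ up to sign. Part (a) is the modulus that was missing. Part (b) overlaps with Suzuki's work over $\mathbb Q(i)$.

If $m/m'\in k^{\times4}$ and $z=1$, then $\Omega=1$, and $L_m,L_{m'}$ are proportional by (a). With Lemma 5 below, this gives Patterson's formula and a sharp bound.

**Corollary.** *Fix $u\in V$. For squarefree $m$,*
$$|m|^{1/4}\ell_m(u)^2=C_u([m])\,W(m)\,\overline{\tilde g(m)},$$
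*where $C_u([m])$ depends only on the class of $m$ in $k^\times/k^{\times4}$. For fourth-power-free $\nu$ one has $\ell_\nu\ll|\nu|^{-1/8+\epsilon}$.*

**The sextic case.** Here unadorned symbols refer to $n=3$, and $L_m\in U$ represents $\ell_m$. Thus $L_d=g(d)|d|^{-2/3}R_dL_1$ for squarefree $d$ (Lemma 5). For $v$ in the complex conjugate space $\overline U$, the function
$$v^\flat(t)=(2,t)\gamma(t)^{-1}v(t)$$
lies in the sextic space $U^{(6)}$. Define $\Lambda_m\in\overline U$ by $\ell^{(6)}_m(v^\flat)=\langle v,\Lambda_m\rangle$. As before, the twists of the $v^\flat$ by units span $U^{(6)}$.

**Theorem 3.** *(a) We have $L_1\ne0$. There is $C_S>0$ such that, for all cube-free $m\in O$,*
$$\Lambda_{m^2}=C_S\sum_{m=m_1m_2}L_{m_1}L_{m_2}.$$
*Here $m_1,m_2$ are squarefree, $m_1$ is taken modulo units, and the product is pointwise. In particular, for a prime $\pi\in k^{\times3}$,*
$$|\pi|^{1/6}\ell^{(6)}_{\pi^2}(v^\flat)=2\,\overline{\tilde g(\pi)}\,\ell_1^{(6)}(v^\flat).$$

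*(b) Let $m\in O^\times$ be a nonsquare, $E=F(\sqrt m)$ and $\delta=1/\sqrt m$. Suppose the ring of $S$-integers of $E$ is principal. Use the index $E$ for the cubic objects attached to $(E,\psi\circ\mathrm{Tr})$. Then $\ell^E_\delta\neq0$ and*
$$\ell^E_\delta(u)\,\Lambda_m(t)=\tfrac32\,c_S\,c_E\,(\mathcal G_E(\delta)u)(1/t)\qquad(u\in U_E,\ t\in k^\times).$$

Every nonsquare $m$ satisfies the hypotheses of (b) once $S$ is enlarged.

### 1.4 The method

Since $\frac14+\frac14+\frac12=\frac13+\frac13+\frac13=1$, the integrals of $\theta_4\theta_4\theta_2$ and $\theta_3\theta_3\theta_3$ diverge logarithmically. The corresponding Rankin–Selberg integrals therefore have double poles, with leading coefficients depending only on constant terms. Unfolding expresses the same coefficients through $|\tau_4|^2$ and $\tau_6$ respectively.

We use Zagier's regularisation [Z], which was applied to other metaplectic integrals in [FDH]. The Stone–von Neumann theorem and the Weil index enter as they do in [W, §§3.7, 4.2].

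## 2. Eisenstein series

We use the following standard facts.

* For coprime $c,c'$ we have $(\frac{c'}c)=(c',c)(\frac c{c'})$.
* We have $\gamma(tt')=\gamma(t)\gamma(t')(t,t')_2$ and $\gamma(O^\times)=1$. For squarefree $d$, the normalised quadratic Gauss sum modulo $d$ is $\gamma(d)$.
* The group $O^\times/O^{\times2}$ has order $2^{|S|}$ and embeds in $k^\times/k^{\times2}$ as its own annihilator.

The definitions give
$$R_zR_{z'}=(z,z')R_{zz'},\qquad R_z\chi_\xi=\chi_\xi(z)\chi_\xi R_z,\qquad R_\xi=\chi_\xi^2\qquad(\xi\in O^\times).$$

Let $G$ be the $n$-fold cover of $SL_2(k)$, generated by $\mu_n$ and the upper and lower unipotents $\mathsf x(r),\mathsf y(r)$. Put
$$\mathsf w(t)=\mathsf x(t)\mathsf y(-1/t)\mathsf x(t),\qquad \mathsf w=\mathsf w(-1),\qquad \mathsf h(t)=\mathsf w(t)\mathsf w,\qquad \mathsf a(t)=\mathsf h(1/t)^{-1}.$$
The Steinberg relations give
$$\mathsf h(t)\mathsf h(t')=(t,t')\mathsf h(tt'),\qquad \mathsf w\mathsf h(t)\mathsf w^{-1}=\mathsf h(1/t),\qquad \mathsf y(r)=\mathsf x(1/r)\mathsf h(r)^{-1}\mathsf w\mathsf x(1/r).\tag{1}$$

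The splittings of the adelic cover over $SL_2(F)$ and over $SL_2(O_p)$, $p\notin S$, lift $SL_2(O)$ to a subgroup $\Delta\subset G$, which has one cusp. For $c\ne0$ the lift of $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ is
$$\Big(\frac dc\Big)\,\mathsf x(a/c)\mathsf h(c)^{-1}\mathsf w\mathsf x(d/c).$$
Indeed, at $p\mid c$ the integral lift is $\mathsf x(b/d)\mathsf h(1/d)\mathsf y(c/d)$, which by (1) is $(d,c)_p$ times the Bruhat product.

Let $B=TN$ be the Borel subgroup and $K$ the standard maximal compact subgroup. A *section* is a smooth map $f_s:G\to U$ with
$$f_s(\zeta\,\mathsf x(r)\mathsf h(z)^{-1}g)=\zeta|z|^{-1-s}R_zf_s(g)\qquad(\zeta\in\mu_n)$$
and $f_s|_K$ independent of $s$. Write $f=f_{1/n}$, and put
$$J_\nu f_s(g)=\int_kf_s(\mathsf w\mathsf x(r)g)\overline{\psi(\nu r)}\,dr,\qquad M=J_0.$$
From (1) we obtain the following formulas, which also hold place by place:
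$$J_\nu f_s(\mathsf a(t)g)=|t|^{1-s}R_tJ_{\nu t^2}f_s(g),\qquad Mf(\mathsf w^{-1}g)=\int_k|r|^{1/n-1}R_{1/r}f(\mathsf w\mathsf x(r)g)\,dr.\tag{2}$$

Schwartz functions on the open cell extend by zero to sections. Hence $\nu\mapsto J_\nu f(1)$ can be any element of $C_c^\infty(k^\times,U)$. We call such $f$ *test sections*. For them, (2) gives
$$Mf(\mathsf w^{-1}\mathsf x(r))=\int_k\mathcal G(\nu)J_\nu f(1)\,\psi(\nu r)\,d\nu.\tag{3}$$

For $K$-finite $f_s$ let $\mathcal E(f_s)(g)=\sum_{g_0\in\Delta_\infty\backslash\Delta}f_s(g_0g)(1)$. By the formula for the lifts, its $\nu$-th Fourier coefficient is $D_\nu(s,J_\nu f_s(g))$, and its constant term is
$$\mathcal E_N(g)=f_s(g)(1)+\frac{\zeta^S(ns)}{\zeta^S(ns+1)}Mf_s(g)(1).$$

From the general theory [KP, MW] we use the following. The series $\mathcal E$ is meromorphic, with at most a simple pole at $s=1/n$. Its residue $\theta_f$ is orthogonal to cusp forms, and differs from its constant term by a function rapidly decreasing in the cusp. Thus
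$$\theta_f(g)=c_S\,Mf(g)(1)+\sum_{0\neq\nu\in O}\ell_\nu(J_\nu f(g)).\tag{4}$$

**Enlarging $S$.** Let $S'=S\cup\Sigma$, and mark objects for $S'$ with a prime. For $u\in U$ there is a unique $\tilde u\in U'$ with $\tilde u(t,\varepsilon)=u(t)$ for $\varepsilon\in\prod_{p\in\Sigma}O_p^\times$. The map $u\mapsto\tilde u$ is an isometry onto the vectors fixed by all these $R_\varepsilon$. It commutes with $R_z$ for $z\in k^\times$, and for $n=4$ it carries $V$ into $V'$. The series $D'_\nu(s,\tilde u)$ is the subseries of $D_\nu(s,u)$ over $c$ prime to $\Sigma$.

The next two lemmas are known in substance, from work of Patterson, Suzuki and Kazhdan–Patterson. We prove them to fix the roots of unity.

**Lemma 4.** *For $0\ne\nu\in O$, we have $\ell'_\nu(\tilde u)=\prod_{p\in\Sigma}(1+q^{-1})^{-1}\,\ell_\nu(u)$.*

*Proof.* We may take $\Sigma=\{p\}$. Extend $f$ to the $K_p$-invariant section $f^0$ with $f^0(g)=\widetilde{f(g)}$ on $G$. Then $\theta_{f^0}$ restricts to $\theta_f$. Let $f^1$ be $f^0$ times the indicator of $B_p\mathsf w\mathsf x(O_p)$. On $G$, the $\nu$-th coefficient of $\theta_{f^1}$ is $\ell_\nu'(\widetilde{J_\nu f(g)})$.

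For $r=\varepsilon\varpi^{-j}\in F_p$ we have
$$R_{1/r}\tilde u=(\varpi,\varepsilon)_p^jR_{\varpi^j}\tilde u.\tag{5}$$
Hence $\int_{O_p}|r|^{1/n-1}R_{1/r}\tilde u\,dr=(1-q^{-1})\sum_{j\ge0}q^{-j}\tilde u=\tilde u$. By (2), $Mf^1$ takes the same value $\widetilde{Mf(g)}$ at $g$ and at $g\mathsf w_p^{-1}$. It is Iwahori-invariant, so it is $K_p$-invariant.

The $K_p$-average of $f^1$ is $\frac q{q+1}f^0$. So $\theta_{f^1}-\frac q{q+1}\theta_{f^0}$ has zero constant term. Being orthogonal to cusp forms, it vanishes. ∎

**Lemma 5.** *We have $\ell_{\nu e^n}=\ell_\nu$. If $\mathrm{ord}_p\nu\equiv-1\bmod n$ for some $p\notin S$, then $\ell_\nu=0$. For $d$ squarefree and prime to $\nu$,*
$$\ell_{\nu d^{n-2}}(u)=\overline{g(\nu,d)}\,|d|^{1/n-1}\,\ell_\nu(R_d^{-1}u).$$

*Proof.* The first claim follows from Lemma 4 by omitting the primes dividing $e$. For coprime $c,c'$, reciprocity gives
$$g(\nu,cc')u(cc')=g(\nu,c)\,g(\nu c^{n-2},c')\,(R_cu)(c').$$

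By Lemma 4 and inclusion–exclusion, the subseries of $D_\nu$ over multiples of $d$ has residue $\ell_\nu(u)\prod_{p\mid d}(q+1)^{-1}$. Its nonzero terms have modulus $dc'$ with $c'$ prime to $d$. So this residue also equals
$$g(\nu,d)|d|^{-1-1/n}\,\ell_{\nu d^{n-2}}(R_du)\prod_{p\mid d}\frac q{q+1}.$$
Since $g(\nu,d)\overline{g(\nu,d)}=|d|$, the last claim follows.

If $\mathrm{ord}_p\nu=n-1$, the nonzero terms with $p\mid c$ have $p^n\,\|\,c$, and $g(\nu,p^n)=-q^{n-1}$. The same comparison gives $\ell_\nu=-q^{-1}\ell_\nu$. ∎

## 3. A Rankin–Selberg integral with a double pole

Let $H$ be the height, so $H=|t|$ on $N\mathsf a(t)K$. We decompose Haar measure as $dr\,|t|^{-2}d^\times t$ times the invariant integral over $B\backslash G$.

Let $\Psi$ be a smooth function on $\Delta\backslash G$ with $\Psi(\zeta g)=\zeta^{-1}\Psi(g)$. Suppose that $\Psi-\Psi_0$ decreases rapidly as $H\to\infty$, where $\Psi_0$ is left $\Delta_\infty N$-invariant and
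$$\Psi_0(\mathsf a(t)g)=|t|^{1+1/n}X(g)(t)$$
for a function $X(g)$ on $k^\times/k^{\times n}$. Let $\Psi_N$ be the constant term of $\Psi$. Let $f_s$ be $K$-finite with values in a subspace $U_0\subset U$ that is stable under the $R_z$ and under $t\mapsto1/t$. For $\mathrm{Re}\,s$ large and $u\in U_0$ put
$$Z(g,s;u)=\int_{k^\times/O^\times}(\Psi_N-\Psi_0)(\mathsf a(t)g)\,u(1/t)\,|t|^{s-1}d^\times t,\qquad I(s)=\int_{B\backslash G}Z(g,s;f_s(g))\,dg.$$
A subscript $-2$ denotes the coefficient of $(s-1/n)^{-2}$.

**Lemma 6.** *The function $I(s)$ is meromorphic, with at most a double pole at $1/n$.*

*(i) $I_{-2}=\kappa c_S\int_{B\backslash G}\operatorname{Av}(X(g)\,Mf(g))\,dg$.*

*(ii) Suppose $\operatorname{Av}(X(g)u)=0$ for all $g$ and all $u\in U_0$. Then the pole is at most simple. Its residue is the limit, as $Y\to\infty$, of the integral of $\Psi\theta_f$ over $\Delta\backslash G$ with the cusp $H>Y$ removed.*

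*(iii) Suppose $Z$ continues meromorphically, and $(s-1/n)^2Z$ is holomorphic near $1/n$ and jointly continuous in $(g,s)$. Then*
$$Z_{-2}(1;u)=\kappa c_S\int_k\operatorname{Av}\big(X(\mathsf w^{-1}\mathsf x(r))\,u\big)\,dr.$$

*Proof.* The function $\Psi^*(g)=\Psi(g)-\sum_{g_0\in\Delta_\infty\backslash\Delta}(1_{H>1}\Psi_0)(g_0g)$ decreases rapidly. Unfolding $\int\Psi^*\mathcal E$ for $\mathrm{Re}\,s$ large gives
$$I(s)=\int_{\Delta\backslash G}\Psi^*\mathcal E(f_s)-\int_{H\le1}\Psi_0\,f_s(\cdot)(1)+\int_{H>1}\Psi_0\,\big(\mathcal E_N-f_s(\cdot)(1)\big),$$
where the last two integrals are over $\Delta_\infty N\backslash G$. For a function $\phi$ on $k^\times/O^\times k^{\times n}$, Tate's volume computation gives
$$\int_{k^\times/O^\times,\ |t|>1}\phi(t)|t|^{-s}d^\times t=\frac{\kappa\operatorname{Av}\phi}{s}.$$
So the second integral has a pole at most at $s=-1/n$, and the third equals
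$$\frac{\kappa}{s-1/n}\,\frac{\zeta^S(ns)}{\zeta^S(ns+1)}\int_K\operatorname{Av}(X\cdot Mf_s).$$
This proves (i). In case (ii) both integrals vanish. So does the integral of $\Psi_0\theta_f$ over $1<H\le Y$, which proves (ii).

The integral in (i) equals $\int_{T\backslash G}\operatorname{Av}(X(g)f(\mathsf wg))\,dg$, which converges absolutely. Substituting $g\mapsto\mathsf w^{-1}g$ turns it into
$$\int_{B\backslash G}\int_k\operatorname{Av}\big(X(\mathsf w^{-1}\mathsf x(r)g)f(g)\big)\,dr\,dg.$$
The $K$-finite sections are uniformly dense in the continuous ones, so we may concentrate $f$ near the identity coset. This proves (iii). ∎

## 4. Proof of Theorem 2

Here $n=4$, so $\gamma$ takes the values $\pm1$. For $a\in O^\times$ put
$$V_a=\chi_aV=\{u\in U:u(tz^2)=(at,z)^2u(t)\}.$$
On $V_a$ we have $R_{tz^2}=(at,z)^2R_t$. The commutator $(z,z')^2$ is nondegenerate on $k^\times/k^{\times2}$, a group of order $4^{|S|}$, and $\dim V_a=2^{|S|}$. By the Stone–von Neumann theorem, $V_a$ is irreducible.

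Define $\sigma_au(t)=\gamma(at)\overline{u(t)}$. This is an antiunitary involution preserving each $V_b$, and
$$\sigma_aR_z=\gamma(az)R_z\sigma_a,\qquad\sigma_a=\chi_a^2\sigma_1,\qquad\langle u,\sigma_au'\rangle=\langle u',\sigma_au\rangle.\tag{6}$$

### 4.1 Unfolding

The Weil representation [We] acts on even Schwartz functions $\Phi$ on $k$ by $\omega(\zeta)=\zeta^2$ and
$$\omega(\mathsf x(r))\Phi(y)=\overline{\psi(ry^2)}\Phi(y),\qquad\omega(\mathsf a(t))\Phi(y)=\gamma(t)|t|^{1/2}\Phi(ty),$$
$$\omega(\mathsf w^{\pm1})\Phi(y)=\hat\Phi(y)=\int_k\Phi(x)\overline{\psi(2xy)}\,dx.$$
The series $\vartheta(g)=\sum_{c\in O}\omega(g)\Phi(c)$ is left $\Delta$-invariant.

Let $f$ take values in $V_a$. We apply §3 to $\Psi=\theta_f\vartheta$, with $U_0=V_b$, and we call the auxiliary section $f'$. By (2) and (4),
$$X(g)=c_S\,\omega(g)\Phi(0)\,\gamma\cdot Mf(g),\qquad(\Psi_N-\Psi_0)(g)=\sum_{c\ne0}\ell_{c^2}(J_{c^2}f(g))\,\omega(g)\Phi(c).$$
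Write $c=de^2$ with $d$ squarefree. Lemma 5 gives $\ell_{c^2}=\overline{g(d)}|d|^{-3/4}\ell\circ R_d^{-1}$. Unfold the sum over units and put $y=ct$. Then $Z(g,s;u)$ equals
$$\sum_{d,e}\overline{g(d)}\,|d|^{-1-s}|e|^{-1/2-2s}\int_{k^\times}\ell\big(R_d^{-1}R_{y/c}J_{y^2}f(g)\big)\,\gamma(y/c)\,u(c/y)\,\omega(g)\Phi(y)\,|y|^{1/4+s}d^\times y,$$
with $d,e$ taken modulo units. On $V_a$, and for $u\in V_b$, we have
$$R_d^{-1}R_{y/c}=(ayd,de)^2(y,d)R_y,\qquad\gamma(y/c)=\gamma(y)\gamma(d)(y,d)^2,\qquad u(c/y)=(bdy,e)^2u(d/y).$$
The product of the three scalars is
$$(ab,e)^2\,\gamma(y)\,\gamma(ad)\,(R_{1/y}u)(d)=(ab,e)^2(ab,y)^2\,\overline{(R_y\sigma_au)(d)},$$
where we used (6). Summing over $d$ and $e$ gives the key formula
$$Z(g,s;u)=L^S(2s+\tfrac12,\chi_{ab}^2)\int_{k^\times}\ell(R_yJ_{y^2}f(g))\,\overline{D_1(\bar s,R_y\sigma_au)}\,(ab,y)^2\,\omega(g)\Phi(y)\,|y|^{1/4+s}d^\times y.\tag{7}$$

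Here $J_{y^2}f(g)$ is bounded in $y$, and $R_y$ takes finitely many values. So (7) continues $Z$ to $\mathrm{Re}\,s>-1/4$, locally uniformly in $g$. The $L$-function is that of the character attached to $F(\sqrt{ab})/F$.

### 4.2 Part (a) for units

Take $b=a$. Both $\zeta^S(2s+\frac12)$ and $D_1$ contribute a pole at $s=1/4$. Lemma 6(iii) becomes
$$\frac\kappa2\int\ell(R_yJ_{y^2}f(1))\,\overline{\ell(R_y\sigma_au)}\,\Phi(y)\frac{dy}{|y|^{1/2}}=\kappa c_S^2\int\langle Mf(\mathsf w^{-1}\mathsf x(r)),\sigma_1u\rangle\Big(\int\Phi(y)\overline{\psi(ry^2)}\,dy\Big)dr.$$
Both sides are continuous in $f|_K$ for the supremum norm, so we may take $f$ to be a test section. By (3), the right side is then
$$\kappa c_S^2\int\langle\mathcal G(y^2)J_{y^2}f(1),\sigma_1u\rangle\,\Phi(y)\,dy.$$
The densities on the two sides are even and continuous on $k^\times$. Comparing them at $y=1$ and using (6) gives
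$$\ell(v)\overline{\ell(v')}=2c_S^2\langle\mathcal G(1)v,\chi_a^2v'\rangle\qquad(v,v'\in V_a).$$
Since $R_{1/(ar)}\chi_a=\chi_a^{-1}R_{1/r}$, we have $\mathcal G(1)\chi_a=\chi_a^3\mathcal G(a)$. Taking $v=\chi_au$ and $v'=\chi_au'$ proves (a) for $m=a$.

### 4.3 Part (b) for units

Let $a,b\in O^\times$. For $v\in V_a$ and $v'\in V_b$ put
$$A_{a,b}(v,v';y)=\ell(R_yv)\overline{\ell(R_y\sigma_av')}(ab,y)^2,\qquad K_{a,b}(v,v',\Phi)=\int A_{a,b}(v,v';y)\,\Phi(y)\frac{dy}{|y|^{1/2}}.$$
Insert the definition of $J_{y^2}$ in (7). The top polar coefficient of $I(s)$ at $1/4$ is then
$$\int_{T\backslash G}K_{a,b}(f(\mathsf wg),f'(g),\omega(g)\Phi)\,dg$$
times a nonzero constant. This constant is $\kappa/2$ if $ab$ is a square, when the pole has order at most two. It is $L^S(1,\chi_{ab}^2)$ otherwise, when the pole is at most simple.

This coefficient is symmetric in $f$ and $f'$. If $ab$ is a square, that is clear from Lemma 6(i). Otherwise $\gamma vv'$ transforms under $t\mapsto tz^2$ by the nontrivial character $(ab,z)^2$, so its average vanishes. Lemma 6(ii) then identifies the coefficient with the limit of the truncated integrals of $\theta_f\theta_{f'}\vartheta$.

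In the expression with $f$ and $f'$ exchanged, substitute $g\mapsto\mathsf w^{-1}g$. We have $f(\mathsf w^{-1}g)=f(\mathsf wg)$ because $R_{-1}=1$. The resulting identity extends to continuous sections by absolute convergence. Concentrating $f$ near $B\mathsf w$ and $f'$ near $B$ gives
$$K_{a,b}(v,v',\Phi)=K_{b,a}(v',v,\hat\Phi).$$
Tate's local functional equation now gives, for characters $\eta$ of $k^\times/k^{\times4}$ with $\eta(-1)=1$,
$$\operatorname{Av}\big(A_{a,b}(v,v';\cdot)\,\eta\big)=\eta(-2)^{-1}\tau(\eta)\operatorname{Av}\big(A_{b,a}(v',v;\cdot)\,\eta^{-1}\big).\tag{8}$$

Take $\eta=\chi_{z^2a/b}$. The unitary map $Y=\chi_{a/b}R_z:V_b\to V_a$ satisfies $R_yY=\eta(y)YR_y$. The functional $\ell$ is represented on $V_a$ by $\chi_aL_a$. Put
$$Q=\langle Y\chi_bL_b,\chi_aL_a\rangle=(z,b)\langle R_zL_b,L_a\rangle.$$
By Schur orthogonality, the two averages in (8) are
$$2^{-|S|}\langle v,Y\sigma_av'\rangle\,Q\qquad\text{and}\qquad2^{-|S|}\langle Yv',\sigma_bv\rangle\,\overline Q.$$
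By (6), $\sigma_bY=\gamma(az)Y\sigma_a$, so $\langle Yv',\sigma_bv\rangle=\gamma(az)\langle v,Y\sigma_av'\rangle$. Also $\eta(-2)=(-1,z)$, since $-2=i(1+i)^2$. Hence
$$Q=\gamma(az)(-1,z)\tau(\eta)\overline Q.$$
This is (b) for $m=a$ and $m'=b$.

### 4.4 Squarefree indices

Let $\Sigma$ consist of the primes dividing $m$, so that $m$ is an $S'$-unit. Apply the factor at $p\in\Sigma$ of $\mathcal G'(m)$ to $\tilde u$, using (5) with $\varpi=m$. The terms with $j\le0$ and $4\mid j$ sum to $1$. The term $j=2$ is
$$q^{-1/2}\sum_{x\bmod p}\psi_p(x^2/m)=\gamma_p(m).$$
All other terms vanish. So $\mathcal G'(m)\tilde u=W(m)\widetilde{\mathcal G(m)u}$. Since $c_{S'}=c_S\prod(1+q^{-1})^{-1}$, part (a) follows from §4.2 and Lemma 4.

For (b), let $\Sigma$ consist of the primes dividing $mm'$. We may assume $L_m,L_{m'}\ne0$. Choose $u$ with $\ell_m(u)\ne0$. By (a), $L'_m$ is proportional to $\mathcal G'(m)\tilde u$. The calculation just made shows that this vector is fixed by $R_\varepsilon$ for $\varepsilon\in O_p^\times$ and $p\mid m$.

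Thus each of the commuting averaging projections over $O_p^\times$, $p\in\Sigma$, fixes $L'_m$ or $L'_{m'}$. By Lemma 4, $\langle R_zL'_{m'},L'_m\rangle$ is therefore a positive multiple of $P$. In view of §4.3 it remains to show that
$$\prod_{p\in\Sigma}\tau_p(\chi_{m/m'})=(-m',m)\,\overline{\tilde g(m)}\,\tilde g(m').\tag{9}$$

Put $G_p(\varpi)=q^{-1/2}\sum_{\varepsilon\in(O/p)^\times}(\varpi,\varepsilon)_p\overline{\psi_p(\varepsilon/\varpi)}$. Then $\tilde g(m)=\prod_{p\mid m}G_p(m)$, and
$$G_p(\varepsilon\varpi)=(\varpi,\varepsilon)_pG_p(\varpi),\qquad\tau_p(\chi_\varpi)=(\varpi,-1)_p\overline{G_p(\varpi)},\qquad\tau_p(\chi_\varpi^{-1})=G_p(\varpi).$$
So $\tau_p(\chi_{m/m'})$ equals $(m,-m')_p\overline{G_p(m)}$ if $p\nmid m'$, and $(m,-m')_pG_p(m')$ if $p\nmid m$. If $p$ divides both, then $\gamma_p(m)=\gamma_p(m')=1$ by (a), so $m/m'$ is a square at $p$. In that case
$$\tau_p(\chi_{m/m'})=1=(m,-m')_p\overline{G_p(m)}G_p(m').$$
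Hilbert reciprocity now gives (9). ∎

## 5. Proof of Theorem 1

Take $S=\{\infty,\lambda\}$ and $\psi_\infty=e^{2\pi i\,\mathrm{Tr}}$. Then $\psi_\lambda=e^{-2\pi i\,\mathrm{Tr}}$ on $O=\mathbb Z[i,\frac12]$, and $\psi_\lambda$ has conductor $\lambda^{-2}$. We have
$$c_S=\frac{\pi}{24\,\zeta_{\mathbb Q(i)}(2)},\qquad \mathcal G_\infty(m)=N(m)^{-1/4}\sqrt{2\pi}\,\frac{\Gamma(1/4)}{\Gamma(3/4)}.$$

Write $F_\lambda^\times=O^\times\times\mathcal P$, where $\mathcal P=1+\lambda^3\mathbb Z_2[i]$ has volume $1/16$. For $z=a+bi\in\mathcal P$, the supplements to biquadratic reciprocity read
$$(i,z)=i^{(1-a)/2},\qquad(\lambda,z)=i^{(a-b-1-b^2)/4}.$$
Hence
$$\alpha(z)=(-1,z)=(-1)^{b/2},\qquad\beta(z):=(\lambda^2,z)=(-1)^{(a+b-1)/4}.$$
For $z,t\in\mathcal P$, the symbol $(z,t)$ is $-1$ if $\alpha(z)=\alpha(t)=-1$, and is $1$ otherwise.

So $V$ is the space of functions on $\mathcal P/\mathcal P^2$, where $\mathcal P^2=1+\lambda^5\mathbb Z_2[i]$, and $(\alpha,\beta)$ are coordinates on this group. On $\mathcal P$ we have $\gamma=\alpha$, since both are characters equal to $-1$ at $-1\pm2i$. With $u_\pm=\beta\cdot1_{\alpha=\pm1}$ we have $\rho_\pm(m)=\ell_m(u_\pm)$ and $\langle u_\pm,u_\pm\rangle=\frac12$.

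**The dyadic integral.** Put $r=\xi z/m$ and $y=m/z$, with $\xi=i^l\lambda^{-j}$ and $z\in\mathcal P$. For $t\in\mathcal P$,
$$\mathcal G_\lambda(m)u(t)=\frac1{16}\sum_\xi2^{j/4}(\xi,t)^2\operatorname*{Av}_{z\in\mathcal P}\big[(\xi,y)\,\psi_\lambda(\xi z)\,(y,t)\,u(ty)\big].$$
A term vanishes unless the character
$$x\mapsto(\xi,1+\lambda^5x)^{-1}\psi_\lambda(\xi z\lambda^5x)$$
of $\mathbb Z_2[i]$ is trivial for some $z$. On $\mathcal P^2$, the character $(\xi,\cdot)$ is trivial if $j,l$ are even. It has conductor $\lambda^6$ if $j$ is even and $l$ is odd, and conductor $\lambda^7$ if $j$ is odd. Three cases remain.

* *$j=9$.* The displayed character takes the value $(-1)^l(-1)^{l+1}=-1$ at $x=1$. These terms vanish.
* *$j,l$ even and $j\le6$.* Here $\psi_\lambda(\xi z)$ is $1$ for $j\le2$, is $-1$ for $j=4$, and is $\alpha(z)$ for $j=6$. The factors multiplying $(y,t)u(ty)$ sum to $4\sqrt2(1+\alpha(m))\beta(y)1_{\alpha(y)=1}$.
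* *$\xi=\pm i/16$.* Here $(\xi,z)^{-1}\psi_\lambda(\xi z)=\beta(z)$. The factors sum to $4(1+\alpha(m))(i,m)\beta(m)\alpha(t)\beta(y)$.

So $\mathcal G_\lambda(m)=0$ on $V$ if $\alpha(m)=-1$. If $\alpha(m)=1$, then $(i,m)\beta(m)=\mathrm{sg}(m)$. The operator kills functions of $\alpha$ alone, and on $u_+,u_-$ it has matrix
$$\frac14\begin{pmatrix}\sqrt2+\mathrm{sg}(m)&\mathrm{sg}(m)\\ \mathrm{sg}(m)&\sqrt2-\mathrm{sg}(m)\end{pmatrix}.$$
This matrix has rank one, as Theorem 2(a) predicts. That theorem gives the stated relation between $\rho_-$ and $\rho_+$, and
$$\rho_\pm(m)\overline{\rho_\pm(m)}=C\,(\sqrt2\pm\mathrm{sg}(m))\,N(m)^{-1/4}\,W(m).$$

**The argument.** Since $\mathfrak g(\bar c)=\overline{\mathfrak g(c)}$, the numbers $\rho_\pm(1)$ are real. Apply Theorem 2(b) with $m'=1$. Take $z=1$ if $\mathrm{sg}(m)=1$, and $z=-1+2i$ otherwise. In the second case $R_zu_+=-u_-$ and $R_zu_-=u_+$. In both cases $P$ is a nonzero real constant times $\rho_+(m)$, and $\Omega=\tau(\chi_x)$ with $x=mz^2$ and $\mathrm{sg}(x)=1$.

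The character $\chi_x$ is trivial on $\pm\mathcal P$, and $\chi_x(i)=\chi_x(\lambda^2)=\beta(m)$. If $\beta(m)=1$, it is unramified of order at most two, so $\Omega=1$. Otherwise it has conductor $\lambda^2$, and
$$\Omega=\tfrac12\big(\psi_\lambda(-1/4)-\psi_\lambda(-i/4)\big)=-1.$$
Thus $\Omega=\beta(m)$. Since $\mathfrak g=\beta\tilde g$, we get $\mathfrak g(m)\rho_\pm(m)=\overline{\rho_\pm(m)}$.

For $m=m_1m_2\equiv1\bmod4$, reciprocity and $\gamma=\alpha$ give
$$\mathfrak g(m_1)\mathfrak g(m_2)=\mathfrak g(m)\,\alpha(m_1)\Big(\frac{m_2}{m_1}\Big)^2=\mathfrak g(m)\prod_{p\mid m_1}\gamma_p(m).$$
The sum over $m_1$ is $\mathfrak g(m)W(m)$. This proves the formula for $\rho_\pm(m)^2$.

**The Dirichlet series.** Put $\Theta(m)=N(m)^{1/4}(\rho_+(m)^2+\rho_-(m)^2)$. For primary $d$, the operator $R_d$ permutes $u_\pm$ up to sign. By Lemma 5, $\Theta$ is supported on elements $md^2e^4$ with $md$ squarefree and $m\equiv1\bmod4$, and
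$$\Theta(md^2e^4)=N(e)\Big(\frac md\Big)^2\,\overline{\mathfrak g(d)}^{\,2}\,\Theta(m)=2\sqrt2\,C\,N(e)\sum_{m=m_1m_2}\overline{\mathfrak g(dm_1)\mathfrak g(dm_2)}.$$
Summing gives the stated identity. ∎

## 6. Proof of Theorem 3

Now $n=3$. We treat the situation of (b) together with the split case $E=F\times F$, $m=1$, $\delta=(1,-1)$. In the split case $U_E$, $\ell^E$ and $\mathcal G_E$ are tensor products, $\theta^E_f$ is a sum of products of two cubic theta functions, and $c_E=c_S^2$.

On $k^\times$ the Hilbert symbol of $E$ is $(\cdot,\cdot)^2$. So $G$ maps to $G_E$, with $\zeta\mapsto\zeta^2$. The formula for the lifts in §2 shows that $\Delta$ maps into $\Delta_E$. We apply §3 to $\Psi=\theta_f^E|_G$ and $U_0=U$. The elements of trace zero in $O_E$ form $\delta O$, so
$$X(g)=c_E\,Mf(g)|_{k^\times},\qquad(\Psi_N-\Psi_0)(g)=\sum_{0\ne\nu\in O}\ell^E_{\delta\nu}(J_{\delta\nu}f(g)).$$
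By Lemma 5, only $\nu=de^3$ with $d$ squarefree contribute, and
$$\ell^E_{\delta\nu}=\overline{g_E(\delta,d)}\,|d|^{-4/3}\,\ell_\delta^E\circ R_d^{-1}.$$

The Hasse–Davenport lifting and duplication formulas, applied at each prime dividing $d$, give
$$g_E(\delta,d)=\Big(\frac md\Big)_3\Big(\frac md\Big)_2\,g(d)^2,\qquad\tilde g^{(6)}(d)=(2,d)^{-1}\gamma(d)\,\tilde g(d)^2.$$
Hence
$$g_E(\delta,d)\,v(d)=|d|^{1/2}g^{(6)}(m,d)\,v^\flat(d)\qquad(v\in\overline U).\tag{10}$$

**Unfolding.** In $Z$ we have
$$\int_{k^\times/O^\times}\sum_\nu=\frac12\sum_{\nu\bmod O^{\times2}}\int_{k^\times}.$$
Substitute $y=\nu t^2$, which is $2^{|S|}$-to-one onto $\nu k^{\times2}$. Modulo cubes $t\equiv d/y$. So $R_d^{-1}R_t=(d,y)^2R_y^{-1}$ on $U_E$, and $u(1/t)=u(y/d)$. Define $v_y\in\overline U$ by
$$\overline{v_y(d)}=(d,y)^2u(y/d).$$

An ideal $(de^3)$ has a generator in $yk^{\times2}$ exactly when $de\in yO^\times k^{\times2}$, and this generator is unique modulo $O^{\times2}$. Detect the condition with the $2^{|S|}$ characters $\eta$ of $k^\times/O^\times k^{\times2}$. Using (2) and (10), we obtain
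$$Z(g,s;u)=\frac12\sum_\eta L^S\Big(\frac{1+3s}2,\eta\Big)\int_{k^\times}\ell_\delta^E(R_y^{-1}J_{\delta y}f(g))\,\overline{D_m^{(6)}(\bar s/2,\eta v_y^\flat)}\,\eta(y)\,|y|^{1/6+s/2}d^\times y.$$
The Jacquet integral is bounded, and it decreases rapidly in $y$ by smoothness of $f$. So this formula continues $Z$ to $\mathrm{Re}\,s>-1/3$, locally uniformly in $g$.

At $s=1/3$, only $\eta=1$ can give a double pole. Lemma 6(iii) yields
$$\frac{2\kappa}3\int_k\ell^E_\delta(R_y^{-1}J_{\delta y}f(1))\,\langle\Lambda_m,v_y\rangle\,\frac{dy}{|y|^{2/3}}=\kappa c_Sc_E\int_k\operatorname{Av}\big(Mf(\mathsf w^{-1}\mathsf x(r))|_{k^\times}\,u\big)\,dr.$$
Both sides are continuous in $f$ for the smooth topology, so we may take a test section on $G_E$. Apply (3) over $E$, writing the frequency as $x+\delta y$ with self-dual measure $dx\,dy$. By Fourier inversion in $x$, the right side becomes
$$\kappa c_Sc_E\int_k\operatorname{Av}\big((\mathcal G_E(\delta y)J_{\delta y}f(1))|_{k^\times}\,u\big)\,dy.$$
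Compare the densities at $y=1$. As $u\in U$ is arbitrary, we get
$$\ell^E_\delta(u')\Lambda_m(t)=\tfrac32c_Sc_E(\mathcal G_E(\delta)u')(1/t)\qquad(u'\in U_E).\tag{11}$$
This is the identity in (b).

**The split case.** Put $Au(t)=(\mathcal G(1)u)(1/t)$. Since $-1$ is a cube, (11) reads
$$\ell(u)\ell(u')\Lambda_1=\tfrac32c_S^3\,Au\cdot Au'\qquad(u,u'\in U).\tag{12}$$
Write $\mathcal G(1)=\sum_{x\in k^\times/k^{\times3}}b(x)R_{1/x}$, where $b(x)=\int_{xk^{\times3}}|r|^{-2/3}\psi(r)\,dr$ is real. The kernel of $A$ is $b(1/tt')\,(t',t)$, so $A$ is Hermitian.

The sum $\sum b(x)$ is a product of Tate gamma factors at $1/3$, so it is nonzero. Also $\mathrm{tr}\,R_z=0$ for noncubes $z$, by the commutation relation. Hence $\mathrm{tr}(\mathcal G(1)R_x)=b(x)\dim U$, and $A\ne0$.

Now (12) shows that $\ell\neq0$, $\Lambda_1\ne0$ and $\ker A=\ker\ell$. Thus $Au=c\,\ell(u)L_1$ with $c$ real and nonzero, and
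$$\Lambda_1=C_SL_1^2,\qquad C_S>0.\tag{13}$$
The nonvanishing of $\ell$, applied over a quadratic field $E$ with the character $\psi(\mathrm{Tr}(\delta\,\cdot))$, gives $\ell_\delta^E\ne0$. This completes (b).

**Cube-free indices.** Let $m$ be cube-free, and let $\Sigma$ contain its prime divisors. Under the action of $\prod_{p\in\Sigma}O_p^\times$, the space $U'$ is the orthogonal sum of the spaces $\chi_{m_1}\tilde U$. Here $m_1$ runs, modulo units, over cube-free products of primes in $\Sigma$. By Lemmas 4 and 5,
$$L'_1=\prod_{p\in\Sigma}(1+q^{-1})^{-1}\sum_{m_1\text{ squarefree}}\chi_{m_1}\tilde L_{m_1}.$$
By Lemma 4 for $n=6$, and by (13) for $S'$,
$$\langle v,\Lambda_{m^2}\rangle=C_{S'}\prod_{p\in\Sigma}(1+q^{-1})\,\langle\chi_m\tilde v,(L'_1)^2\rangle.$$
Expand the square. Averaging over $\prod_{p\in\Sigma}O_p^\times$ removes every term except those with $(m_1m_2)=(m)$. Therefore
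$$\Lambda_{m^2}=C'\sum_{m=m_1m_2}L_{m_1}L_{m_2},$$
where $C'$ depends only on $S$ and $S'$. Taking $m=1$ with the same $S'$ gives $C'=C_S$. ∎
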